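\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\nn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\BL}{\boldsymbol\Lambda}
\newcommand{\TT}{\mathbf T}
\newcommand{\B}{\mathfrak B}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\N}{\mathcal N}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
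\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}

\title[Uniform non-relativistic limit for almost every NLS solution]
{Non-relativistic limit of the nonlinear Klein--Gordon equation:
almost every NLS solution on the circle is a uniform in time limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the defocusing cubic Klein--Gordon equation on the circle, without
external parameters, as the speed of light $c$ tends to infinity. We prove that
almost every solution of the limiting cubic Schr\"odinger equation, of any size
and in any Sobolev space $H^s$ with integer $s\ge0$, is a limit of
Klein--Gordon solutions uniformly for $t\in\R$, provided $c$ avoids a set of
finite Lebesgue measure. The proof rests on a KAM theorem, uniform in $c$, which
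continues finite-gap tori of arbitrary size to linearly stable Klein--Gordon
tori at distance $O(c^{-2})$. We also show that, for $s\ge 2$, ``almost every''
cannot be replaced by ``every''.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
We study the real nonlinear Klein--Gordon (NLKG) equation
\begin{equation}\label{KG}
\frac1{c^2}u_{tt}-u_{xx}+c^2u+u^3=0,\qquad x\in\T=\R/2\pi\Z,
\end{equation}
where $c\ge1$ is the speed of light. Put $D_c=c^{-1}(c^2-\partial_x^2)^{1/2}$,
$v=u_t/c^2$ and $\psi=(D_c^{1/2}u-\ii D_c^{-1/2}v)/\sqrt2$. Then \eqref{KG}
becomes
\begin{equation}\label{KG2}
\ii\psi_t+c^2D_c\psi+\tfrac14D_c^{-1/2}\big[D_c^{-1/2}(\psi+\bar\psi)\big]^3=0 .
\end{equation}
As $c\to\infty$, the function $e^{-\ii c^2t}\psi$ formally solves the nonlinear
Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
\ii\varphi_t-\tfrac12\varphi_{xx}+\tfrac34|\varphi|^2\varphi=0 .
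\end{equation}
Neither equation contains a potential or a small coupling constant.

On bounded time intervals this limit is classical \cite{Tsu,Naj,MNO}; see
\cite{FS,Pas} for tori. On $\R^d$, dispersion gives information for all times
\cite{LW}. On the circle nothing disperses. The frequencies of the two equations
differ by $O(c^{-2})$, so solutions with the same initial datum are expected to
be out of phase after a time of order $c^2$. For a statement valid for all times
one lets the NLKG datum depend on $c$, and the question becomes:
\begin{quote}
\emph{Which solutions of \eqref{NLS} are limits of $e^{-\ii c^2t}\psi_c(t)$,
uniformly for $t\in\R$, with $\psi_c$ solving \eqref{KG2}?}
\end{quote}

Bambusi, Belloni and Giuliani \cite{BBG} obtained the first uniform in time
result on the circle. They constructed small quasi-periodic solutions of the two
equations with matching frequencies, and asked for an extension to almost
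periodic solutions. Cong, Li and Wu \cite{CLW} treated full-dimensional tori.
Their nonlinearity is small, their Fourier coefficients decay faster than any
power, and each of the two equations is modified by a convolution potential
which is adjusted to the frequencies. Belloni \cite{Bel} treated two-dimensional
tori of the complex-valued equation. These works concern special families of
solutions near the origin. Yet \eqref{NLS} is integrable, and \emph{all} its
solutions are almost periodic. We show that almost all of them are uniform
limits, whatever their size, and that some of them are not.

KAM theory for finite-gap tori of arbitrary size goes back to Kuksin \cite{Kuk}.
For \eqref{NLS} it was developed by Berti, Kappeler and Montalto \cite{BKM} for
small semilinear perturbations. Their theorem does not apply here, because the
difference between \eqref{KG2} and \eqref{NLS} is neither bounded nor small.
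The construction of infinite-dimensional tori for one fixed non-integrable
equation \cite{Bou05,BGR,BP} is a different problem, and we do not need to solve
it. Our NLKG solutions are quasi-periodic, and their number of frequencies tends
to infinity with $c$.

\subsection{Main results}
We identify $\varphi=\sum\varphi_je^{\ii jx}$ with its sequence of Fourier
coefficients. The norm of $H^s$ is
$\|\varphi\|_{H^s}^2=\sum\langle j\rangle^{2s}|\varphi_j|^2$, where
$\langle x\rangle=\sqrt{1+x^2}$. The NLS equation has global Birkhoff
coordinates $z=\B(\varphi)$, recalled in Section \ref{sec:birk}. In these
coordinates the flow is $z_n(t)=e^{\ii\omega_n(I)t}z_n(0)$, with $I_n=|z_n|^2$.
Thus every solution lies on a compact invariant torus
\[
\mathcal T(\varphi)=\B^{-1}\{z':\ |z_n'|=|z_n|\text{ for all }n\}.
\]
If $I$ is supported on a finite set $S\subset\Z$, this is the \emph{finite-gap
torus} $\Phi_I(\theta)=\B^{-1}(\sqrt I\,e^{\ii\theta})$, $\theta\in\T^S$. Its
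frequency is $\omega(I)=(\omega_n(I))_{n\in S}$.

\begin{definition}\label{def:negl}
Put $\eta=10^{-3}$ and fix any sequence $(c_i)\subset[1,\infty)$ with
$\sum c_i^{-\eta}<\infty$, for instance $c_i=2^i$. A Borel set
$\mathcal E\subset[1,\infty)$ is \emph{negligible} if it has finite Lebesgue
measure and contains only finitely many of the $c_i$.
\end{definition}

\begin{definition}
A probability measure on $H^s$ is \emph{admissible} if it is absolutely
continuous with respect to the law of a series $\sum X_ne^{\ii nx}$ which
converges in $H^s$ almost surely, where the $X_n$ are independent complex random
variables having densities.
\end{definition}

Examples are the Gaussian series $\sum a_ng_ne^{\ii nx}$ with $a_n>0$ and
$\sum\langle n\rangle^{2s}a_n^2<\infty$ and, for $s=0$, the Gibbs measure of
\eqref{NLS} \cite{Bou94}. No smallness is required.

Our first result gives NLKG tori of arbitrary size. A torus is called
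\emph{linearly stable} if the linearized equation along its solutions is
reducible to a constant coefficient system with purely imaginary spectrum, by a
quasi-periodic change of variables which is bounded, together with its inverse,
on every $H^s$. We write $\one=(1,\dots,1)$.

\begin{theorem}\label{th1}
Let $S\subset\Z$ be finite and non-empty. For Lebesgue almost every
$I\in(0,\infty)^S$ there are a negligible set $\mathcal E$ and constants $C_s$
with the following property. For every $c\notin\mathcal E$, equation \eqref{KG2}
has a linearly stable, real analytic invariant torus $\theta\mapsto K_c(\theta)$,
$\theta\in\T^S$, carrying the linear flow with frequency
$\nu=\omega(I)+c^2\one$, and for every $s\ge0$
\begin{equation}\label{rate}
\sup_{\theta\in\T^S}\ \sup_{t\in\R}\
\big\|e^{-\ii c^2t}K_c(\theta+\nu t)-\Phi_I(\theta+\omega(I)t)\big\|_{H^s}
\le C_s\,c^{-2}.
\end{equation}
\end{theorem}

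The next theorem is the main result of the paper.

\begin{theorem}\label{th2}
Let $s\ge0$ be an integer.

\textbf{(1)} Let $\mathbb P$ be an admissible measure on $H^s$. For
$\mathbb P$-almost every initial datum, the solution $\varphi$ of \eqref{NLS}
has the following property. There are a negligible set $\mathcal E$ and, for
$c\notin\mathcal E$, real analytic quasi-periodic solutions $\psi_c$ of
\eqref{KG2} such that
\[
\lim_{c\to\infty,\ c\notin\mathcal E}\ \ \sup_{t\in\R}\
\big\|e^{-\ii c^2t}\psi_c(t)-\varphi(t)\big\|_{H^s}=0 .
\]

\textbf{(2)} For \emph{every} $\varphi_0\in H^s$ and \emph{every} large $c$,
equation \eqref{KG2} has a linearly stable invariant torus $\mathcal T_c$ such
that $\mathcal T_c\to\mathcal T(\varphi_0)$ as $c\to\infty$, in the Hausdorff
distance of $H^s$.
\end{theorem}

So every torus is a limit. This is not so for every individual solution.

\begin{theorem}\label{th3}
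There are real analytic quasi-periodic solutions $\varphi$ of \eqref{NLS}, both
arbitrarily small and arbitrarily large in $H^2$, with the following property.
For some $\delta_*>0$, all large $c$, and every solution $\psi\in C(\R;H^2)$ of
\eqref{KG2},
\[
\sup_{t\ge0}\big\|e^{-\ii c^2t}\psi(t)-\varphi(t)\big\|_{H^2}\ge\delta_* .
\]
\end{theorem}

\begin{remark}
\textbf{(1)} Let $\mathfrak d_c(\varphi)$ be the infimum of
$\sup_t\|e^{-\ii c^2t}\psi(t)-\varphi(t)\|_{H^s}$ over all solutions
$\psi\in C(\R;H^{\max(s,1)})$ of \eqref{KG2}. As the infimum of a Borel function
over a Polish space, it is universally measurable in $\varphi(0)$. Every
sequence $c_i\to\infty$ has a subsequence with $\sum c_i^{-\eta}<\infty$.
Hence Theorem \ref{th2} also gives $\mathfrak d_c\to0$ in probability as
$c\to\infty$ through \emph{all} real values.

\textbf{(2)} We obtain no rate for infinite-gap solutions, and we do not know
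whether the set $\mathcal E$ in Theorem \ref{th2} can be taken bounded. We do
not construct infinite-dimensional NLKG tori at fixed $c$. The focusing equation
is not treated.
\end{remark}

\subsection{Comments and outline of the proof}
There are four main issues.

\textbf{(i) The perturbation is singular and the solution is large.}
In Birkhoff coordinates, the difference of the two linear parts is an unbounded
operator which is no longer diagonal.

\textit{Strategy.} We never transform the nonlinear equation. We use the Birkhoff
map only to produce a finite-gap torus and its Floquet solutions, as in
\cite{Kuk}. These serve as a frame for the modes $|j|\le c^{1/4}$. For the higher
modes we build a frame from the relativistic dispersion relation. The two frames
fit together because the Birkhoff map is one-smoothing. A Newton scheme then
corrects the torus and the frame simultaneously, in the spirit of
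\cite{Mos,LV}, with estimates independent of $c$.

\textbf{(ii) Resonances that the NLS equation does not see.}
Mass is not conserved by \eqref{KG2}. Four or more slow quanta can therefore
resonate with two modes of wave number comparable to $c$. Such resonances were
identified in \cite{BBG}, from which we also take the use of translation
invariance to control them.

\textit{Strategy.} We show that these divisors are transversal in the frequency
for almost every finite-gap torus, and that at low order they can be small only
for a thin set of values of $c$.

\textbf{(iii) Infinitely many frequencies.}
Following \cite{BBG} we match frequencies, and following \cite{CLW} we match
only those of the low modes.

\textit{Strategy.} The given solution is approximated, uniformly in time, by a
finite-gap solution with exactly the same low frequencies. The actions of the
intermediate modes are left free, and they take the place of external
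parameters. No derivative is lost.

\textbf{(iv) The obstruction.}
Equation \eqref{KG} differs from a sinh--Gordon equation by terms of degree at
least five, so the first higher conservation law of the latter \cite{DB} holds
up to an explicit defect. We deduce that $\int u^3u_x^3\,dx$ has time average
zero on every bounded solution. Some resonant NLS solutions are incompatible
with this constraint.

Section \ref{sec:struct} describes the two equations. Section \ref{sec:norm}
introduces the norms and builds the approximate solution. Section \ref{sec:kam}
contains the KAM theorem, and Section \ref{sec:proof} the proofs of the main
results. The measure estimates are in Section \ref{sec:meas}. Two lemmas about
the NLS equation are proved in the Appendix.

\section{Structure of the NLS and NLKG equations}\label{sec:struct}

\subsection{Birkhoff coordinates}\label{sec:birk}
We use the symplectic structure for which Hamilton's equations are
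$\dot\varphi_j=\ii\,\partial H/\partial\bar\varphi_j$. The only deep input of the
paper is the following known result.

\begin{theorem}\label{birk}
There is a symplectic map $\B:H^0\to H^0$, $\varphi\mapsto z=(z_n)_{n\in\Z}$,
with the following properties.
\begin{itemize}
\item[(B1)] $\B(0)=0$, $d\B(0)=\Id$, and $\B$ is a real analytic diffeomorphism
of $H^s$ for every integer $s\ge0$.
\item[(B2)] The actions $I_n=|z_n|^2$ are determined by the periodic spectrum of
the Zakharov--Shabat operator with potential $\varphi$. On $H^1$,
$\sum|\varphi_n|^2=\sum I_n$ and $\sum n|\varphi_n|^2=\sum nI_n$.
\item[(B3)] On $H^1$ the flow of \eqref{NLS} is
$z_n(t)=e^{\ii\omega_n(I)t}z_n(0)$. The map
$I\mapsto(\omega_n(I)-n^2/2)_n\in\ell^\infty$ is real analytic on
$\{I\ge0:\sum\langle n\rangle^2I_n<\infty\}$. As $I\to0$,
\begin{equation}\label{exp}
\omega_n(I)=\tfrac12n^2+\mu-\tfrac34I_n+O(|I|^2),\qquad
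\mu:=\tfrac32\sum_jI_j .
\end{equation}
\item[(B4)] $\B-\Id$ and $\B^{-1}-\Id$ are real analytic from $H^1$ to $H^2$.
\end{itemize}
\end{theorem}

The coordinates are constructed in \cite{GK}, and (B4) is proved in \cite{KST}.
The statements are collected in \cite[Section 1]{KM} and \cite[Section 3]{BKM};
see \cite[Sections 1--2]{KMol} for (B2). Formula \eqref{exp} is the Birkhoff
normal form of order four, cf.\ \cite{KP}. These references treat
$\ii q_t=-q_{xx}+2|q|^2q$ on $\R/\Z$. We have put
$\varphi(t,x)=(\sqrt3\pi)^{-1}\bar q(t/8\pi^2,x/2\pi)$ and relabelled the
coordinates so that $d\B(0)=\Id$.

By (B2), $\B$ commutes with the gauge transformations and with the translations,
which multiply the $n$-th coordinate by $e^{\ii y}$ and by $e^{\ii ny}$. The
next lemma is needed only for $s=0$, and is proved in the Appendix.

\begin{lemma}\label{L2}
Each $\omega_n$ extends to a real analytic function of $z\in H^0$, and the
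formula for the flow in \emph{(B3)} holds on $H^0$.
\end{lemma}

\subsection{Regular finite-gap tori}
Fix a finite non-empty $S\subset\Z$. Put $b=\#S$ and $\nn=(n)_{n\in S}$. For
$k\in\Z^S$ put $|k|=\sum|k_n|$ and $\sigma(k)=\sum k_n$. We call
$I\in(0,\infty)^S$ \emph{regular} if $\partial\omega/\partial I$ is invertible
and, in the local coordinate $\omega$,
\begin{equation}\label{reg}
\nabla_\omega\mu\notin\Gamma:=\{\sigma(k)k/4:\ k\in\Z^S\}.
\end{equation}

\begin{lemma}\label{lem:reg}
The regular actions form an open set of full measure.
\end{lemma}

\begin{proof}
The set is open because $\Gamma\subset\frac14\Z^S$ is discrete. Its complement
is contained in the union of the analytic sets
$\det\partial\omega/\partial I=0$ and
$(\partial\omega/\partial I)^T\sigma(k)k/4=\frac32\one$, $k\in\Z^S$. It suffices
to check that none of these equations holds at $I=0$. There, by \eqref{exp},
$\partial\omega/\partial I=\frac34(2\cdot\one\one^T-\Id)$ is invertible and
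$\nabla_\omega\mu=\frac2{2b-1}\one$. This vector lies in $\Gamma$ only if
$b(2b-1)l^2=8$ for some integer $l$, which is impossible.
\end{proof}

Fix a regular action and a small closed ball $\OO\subset\R^S$ centered at its
frequency. We use $\omega\in\OO$ as the parameter, and regard $I$, $\mu$ and the
$\omega_j$, $j\notin S$, as functions of $\omega$. We take $\OO$ so small that
\begin{equation}\label{ball}
\nabla\mu(\OO)\subset B(g_*,r_*),\qquad \operatorname{dist}(g_*,\Gamma)\ge2r_*,
\end{equation}
for some $g_*\in\R^S$ and $r_*>0$. Constants $C$ may depend on $S$, on $\OO$ and
on the number $\gamma$ introduced in Section \ref{sec:kam}. They never depend on
$c$ or on the step of the iteration.

\subsection{The NLKG equation in Fourier coefficients}
Let $\X=\Z\times\{1,-1\}$. The index $\alpha=(j,q)$ labels the coordinate
$\psi_j$ if $q=1$, and its complex conjugate if $q=-1$. We write
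\[
j_\alpha=j,\qquad q_\alpha=q,\qquad m_\alpha=qj,\qquad \bar\alpha=(j,-q).
\]
Let $\ZZ$ consist of the \emph{normal} indices $(j,\pm1)$, $j\notin S$, and of
$2b$ \emph{tangential} indices $\sy_n,\sx_n$, $n\in S$, which will label the
action and angle directions. A tangential index has $m_\alpha=q_\alpha=0$ and
$\bar\alpha=\alpha$. Put $\iota_\alpha=-1$ if $\alpha$ is one of the $\sx_n$,
and $\iota_\alpha=1$ otherwise.

\begin{definition}
A \emph{matrix} is a family of \emph{real} numbers $X_{\alpha\beta}(k)$, with
$k\in\Z^S$ and with each of $\alpha,\beta$ running over $\X$ or $\ZZ$, which
obeys the momentum rule
\begin{equation}\label{mom}
X_{\alpha\beta}(k)=0\quad\text{unless}\quad k\cdot\nn=m_\alpha-m_\beta .
\end{equation}
We identify it with $X(\theta)=\sum_kX(k)e^{\ii k\cdot\theta}$ and multiply
matrices accordingly. A \emph{vector} is a matrix with one column, whose index
has $m=q=0$, $\iota=1$ and is fixed by the bar.

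The \emph{charge} of an entry is $\chi=\sigma(k)-q_\alpha+q_\beta$. The
\emph{neutral part} $X^{\rm n}$ keeps the entries with $\chi=0$. We call $X$
\emph{even} if
$X_{\bar\alpha\bar\beta}(-k)=\iota_\alpha\iota_\beta X_{\alpha\beta}(k)$, and
\emph{odd} if this holds with the opposite sign.
\end{definition}

In a product, charges add and parities multiply. The operator
$\D_n=-\ii\partial_{\theta_n}$ multiplies entries by $k_n$ and changes the
parity. For given $\beta$ and $k$, at most $2b+2$ indices $\alpha$ satisfy
\eqref{mom}.

Put $\Lambda_j=c^2\langle j/c\rangle$ and $w_j=\langle j/c\rangle^{-1/2}$, and
write $\Lambda_\alpha,w_\alpha$ for their values at $j=j_\alpha$. For a scalar
series $f$, define a vector and a matrix on $\X$ by
\[
\mathsf N[f]_\alpha(k)=q_\alpha w_\alpha f(k),\qquad
\mathsf V[f]_{\alpha\beta}(k)=q_\alpha w_\alpha w_\beta f(k)
\]
on the entries allowed by \eqref{mom}. For a vector $K$ on $\X$ let
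\[
U(K)=\sum_\alpha w_\alpha K_\alpha,\qquad
\N(K)=\mathsf N\big[\tfrac14U(K)^3\big],\qquad
V(K)=\mathsf V\big[\tfrac34U(K)^2\big]=d\N(K).
\]
With $\nu=\omega+c^2\one$ and $\BL=\diag(q_\alpha\Lambda_\alpha)$, set
\begin{equation}\label{F}
F(K)=-\nu\cdot\D K+\BL K+\N(K).
\end{equation}
If $K$ is even, then $F(K)$ and $V(K)$ are odd, and $K_{\bar\alpha}(\theta)$ is
the complex conjugate of $K_\alpha(\theta)$. If $\psi_j=K_{(j,1)}(\theta)$, the
momentum rule gives $D_c^{-1/2}(\psi+\bar\psi)(x)=U(K)(\theta+x\nn)$. Hence an
even, exponentially decaying solution of $F(K)=0$ yields the real analytic
solutions $\psi_j(t)=K_{(j,1)}(\theta+\nu t)$ of \eqref{KG2}.

Let $U^\infty,\N^\infty,V^\infty$ be defined in the same way with $w_j\equiv1$,
and let $\BL^\infty=\diag(q_\alpha j_\alpha^2/2)$. For an even neutral vector
$\Phi$, the NLS equation reads
\begin{equation}\label{NLSlat}
-\omega\cdot\D\Phi+\BL^\infty\Phi+\N^\infty(\Phi)^{\rm n}=0 .
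\end{equation}

\begin{definition}
A \emph{normal form} is a $\theta$-independent matrix
$A=\diag(\lambda_\beta)+\TT$ on $\ZZ$ of the following type. For normal indices
$\lambda_{(j,q)}=q\Omega_j$, and for tangential indices $\lambda_\beta=0$. The
only non-zero entries of $\TT$ are $\TT_{\sx_l\sy_n}=T_{ln}$.
\end{definition}

A normal form is odd, $\TT^2=0$, and its rows $\sy_n$ vanish. Given $K$, an
invertible matrix $M$ with rows in $\X$ and columns in $\ZZ$, and a normal form
$A$, we define the \emph{remainder} $R=R(K,M,A)$ by
\begin{equation}\label{R}
-\nu\cdot\D M+(\BL+V(K))M=M(A+R).
\end{equation}
Equivalently, for every vector $\xi$ on $\ZZ$,
\begin{equation}\label{conj}
dF(K)[M\xi]=M\big(-\nu\cdot\D\xi+A\xi+R\xi\big).
\end{equation}
Such identities are understood column by column. In a fixed column the factors
$\nu\cdot\D$, $\BL$ and $A$ grow only polynomially in $k$, so all sums converge
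absolutely. Our aim is to solve $F(K)=0$ and $R=0$.

\section{The norms and the approximate solution}\label{sec:norm}

\subsection{The norms}
For a function on $O\subset\OO$, let $|\cdot|_O$ be the sum of its supremum and
its Lipschitz constant. For a matrix depending on $\omega\in O$ put
\[
\|X\|_\rho=\sup_\beta\sum_{\alpha,k}e^{\rho|k|}|X_{\alpha\beta}(k)|_O,\qquad
\|X\|^+_\rho=\sup_\beta\ \langle m_\beta/c\rangle
\sum_{\alpha,k}e^{\rho|k|}|X_{\alpha\beta}(k)|_O .
\]
The first norm is also used for vectors and scalar series. Let $\Pi_L$ be the
truncation to $|k|\le L$.

\begin{lemma}\label{alg}
For $0<\delta<\rho\le1$,
\begin{gather*}
\|XY\|_\rho\le\|X\|_\rho\|Y\|_\rho,\qquad
\|XY\|_\rho^+\le\|X\|_\rho\|Y\|^+_\rho,\\
\|XY\|^+_{\rho-\delta}\le C\delta^{-1}\|X\|^+_\rho\|Y\|_\rho,\qquad
\|\mathsf V[f]\|^+_{\rho-\delta}\le C\delta^{-1}\|f\|_\rho .
\end{gather*}
In both norms, $\|(1-\Pi_L)X\|_{\rho-\delta}\le e^{-\delta L}\|X\|_\rho$. On
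bounded sets, $\|\N(K+\zeta)-\N(K)-V(K)\zeta\|_\rho\le C\|\zeta\|_\rho^2$.
\end{lemma}

\begin{proof}
The third and fourth bounds follow from
$\langle m/c\rangle\le(1+|m-m'|)\langle m'/c\rangle$ and \eqref{mom}, since
$(1+|k\cdot\nn|)e^{-\delta|k|}\le C\delta^{-1}$. The others are immediate,
because $|\cdot|_O$ is submultiplicative and $w_j\le1$.
\end{proof}

\subsection{The Floquet frame of the NLS equation}
Let $A^\infty=\diag(\lambda^\infty_\beta)+\TT$ be the normal form with
$\Omega_j=\omega_j$ and $T=\Id$. The next lemma is deduced from Theorem
\ref{birk} in the Appendix.

\begin{lemma}\label{floq}
If $\OO$ is small enough, there are $\rho_0\in(0,\frac14]$, an even neutral
vector $\Phi$ on $\X$, and an invertible even neutral matrix $W$ with rows in
$\X$ and columns in $\ZZ$, with the following properties.

\textbf{(1)} Up to a translation of $\theta$, $(\Phi_{(j,1)}(\theta))_j$ is the
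finite-gap torus $\Phi_I(\theta)$. It solves \eqref{NLSlat}.

\textbf{(2)} The column $\sx_n$ of $W$ is $\D_n\Phi$, and
\begin{equation}\label{Weq}
-\omega\cdot\D W+\big(\BL^\infty+V^\infty(\Phi)^{\rm n}\big)W=WA^\infty .
\end{equation}

\textbf{(3)} The entries of $\Phi$, $W$ and $W^{-1}$ are bounded in
$|\cdot|_\OO$ by $Ce^{-5\rho_0|k|}$. For normal $\beta$,
\begin{equation}\label{smooth}
|W_{\alpha\beta}(k)-\delta_{\alpha\beta}\delta_{k0}|_\OO
\le C\langle j_\beta\rangle^{-1}e^{-5\rho_0|k|}.
\end{equation}
\end{lemma}

\subsection{The approximate solution}
From now on $c$ is large and $J=c^{1/4}$. An index $\beta\in\ZZ$ is \emph{high}
if it is normal with $|j_\beta|>J$, and \emph{low} otherwise. We shall use
\begin{equation}\label{taylor}
0\le\Lambda_j-c^2\le\frac{j^2}2,\qquad
\Big|\Lambda_j-c^2-\frac{j^2}2\Big|\le\frac{j^4}{c^2},\qquad
0\le1-w_j\le\frac{j^2}{c^2}.
\end{equation}
If $|j|,|j'|\ge J/2$ and $jj'>0$, then also
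\begin{equation}\label{gap}
\tfrac14J\,|j-j'|\le|\Lambda_j-\Lambda_{j'}|\le c\,|j-j'|,\qquad
\Lambda_j-c^2\ge\tfrac1{10}J^2 .
\end{equation}

\begin{lemma}\label{high}
Let $\alpha,\beta\in\X$ and $|k|\le J^{1/2}$ satisfy
$k\cdot\nn=m_\alpha-m_\beta$ and $\max(|j_\alpha|,|j_\beta|)>J$. Then
\[
\Delta^{\rm f}:=k\cdot\nu-q_\alpha\Lambda_\alpha+q_\beta\Lambda_\beta
\]
satisfies $|\Delta^{\rm f}|\ge J/8$ on $\OO$, except possibly in two cases:
\begin{itemize}
\item[(a)] $\alpha=\beta$ and $\sigma(k)=0$;
\item[(b)] $q_\alpha=-q_\beta$ and $q_\beta\sigma(k)\le-3$.
\end{itemize}
\end{lemma}

\begin{proof}
Both $|j_\alpha|$ and $|j_\beta|$ are at least $J/2$, and
$k\cdot\nu=c^2\sigma(k)+O(J^{1/2})$. Suppose $q_\alpha=q_\beta$, so that
$|j_\alpha-j_\beta|\le CJ^{1/2}$. By \eqref{gap},
$|\Delta^{\rm f}|\ge c^2-CcJ^{1/2}$ if $\sigma(k)\ne0$, and
$|\Delta^{\rm f}|\ge J/4-CJ^{1/2}$ if $\sigma(k)=0$ and $\alpha\ne\beta$. If
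$q_\alpha=-q_\beta$ and $q_\beta\sigma(k)\ge-2$, then
$q_\beta\Delta^{\rm f}\ge\Lambda_\alpha+\Lambda_\beta-2c^2-CJ^{1/2}\ge J^2/8$.
\end{proof}

Let $A^0$ be the normal form with $T=\Id$ and
\begin{equation}\label{Om0}
\Omega^0_j=c^2+\omega_j\quad(|j|\le J),\qquad
\Omega_j^0=\Lambda_j+\mu w_j^2\quad(|j|>J).
\end{equation}
By (B3) and \eqref{taylor}, $|\Omega_j^0-\Lambda_j|_\OO\le Cw_j^2$ for all
$j\notin S$.

\begin{proposition}\label{init}
There are an even vector $K^0$ and an invertible even matrix $M^0$ such that, on
$\OO$,
\begin{gather*}
\|K^0-\Phi\|_{\rho_0}+\|F(K^0)\|_{\rho_0}\le C_0c^{-2},\\
\|M^0-W\|_{\rho_0}+\|R(K^0,M^0,A^0)\|^+_{\rho_0}\le C_0c^{-1/4}.
\end{gather*}
\end{proposition}

\begin{proof}
The norms $\|\cdot\|_{4\rho_0}$ of $\Phi$, $W$ and $W^{-1}$ are finite. Powers
of $|k|$, and the losses in Lemma \ref{alg}, will be absorbed by decreasing
$4\rho_0$ to $\rho_0$. Let $\mathbf q=\diag(q_\alpha)$. For every matrix $X$,
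\begin{equation}\label{fast}
-c^2\one\cdot\D X+c^2\mathbf qX-c^2X\mathbf q=-c^2\chi X
\qquad\text{entry by entry.}
\end{equation}
Let $\chi^{-1}X$ denote the matrix with entries $X_{\alpha\beta}(k)/\chi$ for
$\chi\ne0$, and $0$ for $\chi=0$. Its parity is opposite to that of $X$.

\textbf{Step 1. The torus.}
Put $K^0=\Phi+c^{-2}\chi^{-1}\N^\infty(\Phi)$. By \eqref{fast}, the terms of
$F(K^0)$ which carry the factor $c^2$ add up to
$-(\N^\infty(\Phi)-\N^\infty(\Phi)^{\rm n})$. Since $|j_\alpha|\le C|k|$ on the
support of a vector, \eqref{taylor} shows that the other terms add up to
$-\omega\cdot\D\Phi+\BL^\infty\Phi+\N^\infty(\Phi)+O(c^{-2})$. Thus
$F(K^0)=O(c^{-2})$ by \eqref{NLSlat}.

Put $f=\frac34U^\infty(\Phi)^2$. In the same way,
\begin{equation}\label{Vf}
\|V(K^0)-\mathsf V[f]\|^+_{2\rho_0}\le Cc^{-2}.
\end{equation}
The series $f$ is supported on $\sigma(k)\in\{0,\pm2\}$. Its part with
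$\sigma(k)=k\cdot\nn=0$ is its average over gauge transformations and
translations. This average is $\frac32$ times the mean of $|\Phi_I(\theta)|^2$
over $x$, which is constant on the torus. Hence
\begin{equation}\label{mass}
f(0)=\mu,\qquad f(k)=0\quad\text{if }k\ne0\text{ and }\sigma(k)=k\cdot\nn=0 .
\end{equation}

We now define $M^0$ column by column and estimate
\[
G=-\nu\cdot\D M^0+(\BL+V(K^0))M^0-M^0A^0 .
\]
The matrix $A^0$ does not mix low and high columns.

\textbf{Step 2. Low columns.}
On these columns $A^0=c^2\mathbf q+A^\infty$, and we put
\[
M^0=W+c^{-2}W^1,\qquad W^1=\chi^{-1}\big(V^\infty(\Phi)W\big).
\]
Since $W$ is neutral, \eqref{fast} and \eqref{Weq} give
\begin{align*}
G={}&(\BL-c^2\mathbf q-\BL^\infty)W+\big(V(K^0)-V^\infty(\Phi)\big)W\\
&+c^{-2}\big(-\omega\cdot\D W^1+(\BL-c^2\mathbf q+V(K^0))W^1-W^1A^\infty\big).
\end{align*}
In a low column of $W$ or $W^1$, the entries at $k$ have
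$|j_\alpha|\le J+C|k|$. By \eqref{taylor} and \eqref{Vf}, these columns of $G$
are $O(J^4/c^2)=O(c^{-1})$. Their weight $\langle m_\beta/c\rangle$ is at most
$2$.

\textbf{Step 3. High columns.}
Here we put
$M^0_{\alpha\beta}(k)=\delta_{\alpha\beta}\delta_{k0}+Y_{\alpha\beta}(k)$, where
\[
Y_{\alpha\beta}(k)=\mathsf V[f]_{\alpha\beta}(k)/\Delta^{\rm f}
\]
if $|k|\le J^{1/2}$, $|\sigma(k)|\le2$ and we are not in case (a) of Lemma
\ref{high}. All other entries of $Y$ are zero. Case (b) does not occur, so
$|1/\Delta^{\rm f}|_\OO\le C/J$ and $\|Y\|^+_{2\rho_0}\le C/J$. By \eqref{mass},
the only non-zero entry of $\mathsf V[f]$ in case (a) is
$\mathsf V[f]_{\beta\beta}(0)=q_\beta\mu w_\beta^2$. It cancels the term
$\mu w_j^2$ in \eqref{Om0}. Therefore the column $\beta$ of $G$ is that of
\[
(1-\Pi_{J^{1/2}})\mathsf V[f]+\mathsf V[f]\,Y-q_\beta\mu w_\beta^2\,Y
+\big(V(K^0)-\mathsf V[f]\big)M^0 .
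\]
By Lemma \ref{alg} and \eqref{Vf}, this is $O(1/J)$ in $\|\cdot\|^+_{\rho_0}$.

\textbf{Step 4. Conclusion.}
The matrix $M^0$ is even. The difference $M^0-W$ is $O(c^{-2})$ on the low
columns. On the high columns it is $O(1/J)$, by \eqref{smooth}. So $M^0$ is
invertible by a Neumann series, with $\|(M^0)^{-1}\|_{\rho_0}\le C$. Finally
$R=(M^0)^{-1}G$.
\end{proof}

\section{KAM theorem}\label{sec:kam}

\subsection{The homological equations}
A \emph{triple} is an element $(k,\alpha,\beta)$ of $\Z^S\times\ZZ\times\ZZ$
with $k\cdot\nn=m_\alpha-m_\beta$. It is \emph{trivial} if $k=0$ and
$q_\alpha=q_\beta$. In that case either $\alpha=\beta$ or both indices are
tangential. Its \emph{divisor} with respect to a normal form $A$ is
\[
\Delta(k,\alpha,\beta)=k\cdot\nu-\lambda_\alpha+\lambda_\beta .
\]
We write $[R]$ for the part of a matrix $R$ supported on trivial triples. If $R$
is odd, its $\sx\sx$ and $\sy\sy$ blocks vanish at $k=0$. Hence
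\begin{equation}\label{split}
[R]=A'+\TT',
\end{equation}
where $A'$ is a normal form and $\TT'$ has only the entries
$\TT'_{\sy_l\sx_n}(0)=T'_{ln}$.

We fix the exponents
\begin{equation}\label{expo}
\tau_0=b+2,\quad \kappa=\frac{10^{-4}}{\tau_0},\quad p=b+\frac3\kappa,\quad
\tau_1=p+\frac3\kappa+1,\quad\tau=\tau_1+p,
\end{equation}
and put $\eps_0=c^{-1/5}$. All normal forms below will satisfy
$\|A-A^0\|_0^+\le\eps_0^{1/2}$. This implies
\begin{equation}\label{Aclose}
|\Omega_j-\Omega_j^0|_O\le\eps_0^{1/2}w_j^2,\qquad
|\Omega_j-\Lambda_j|_O\le Cw_j^2,\qquad |T^{\pm1}|_O\le C .
\end{equation}

\begin{lemma}\label{hom}
Let $L$ be large and $P=L^\tau$. Suppose that \eqref{Aclose} holds and that
$|\Delta|\ge P^{-1}$ on $O$ for all non-trivial triples with $|k|\le L$. For an
odd vector $g$ and an odd matrix $R$ on $\ZZ$, there are an even vector $\xi$
and an even matrix $Y$ such that
\begin{align*}
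-\nu\cdot\D\xi+A\xi&=-\Pi_Lg,&\|\xi\|_\rho&\le CP^6\|g\|_\rho,\\
-\nu\cdot\D Y+AY-YA&=[R]-\Pi_LR,&\|Y\|^+_\rho&\le CP^9\|R\|_\rho^+ .
\end{align*}
\end{lemma}

\begin{proof}
The Lipschitz constant of $\Delta$ is at most $CL$, so $|1/\Delta|_O\le P^3$.
Let $\ad Y=\TT Y-Y\TT$. This operator preserves the set of trivial triples and
commutes with multiplication by $\Delta$, and $\ad^3=0$. On non-trivial triples
the second equation reads $(\Delta-\ad)Y=\Pi_LR$. We solve it by
\[
Y=\sum_{i=0}^2\Delta^{-i-1}\ad^i(\Pi_LR),
\]
and put $Y=0$ on trivial triples.

The divisors of the first equation are those of the triples with $\beta$
tangential. On the non-trivial ones we put
$\xi=(\Delta^{-1}+\Delta^{-2}\TT)\Pi_Lg$. There remain the tangential components
at $k=0$. Since $g$ is odd, $g_\sy(0)=0$, and we take
$\xi_\sy(0)=-T^{-1}g_\sx(0)$ and $\xi_\sx(0)=0$. The claims on parity hold
because $\Delta$ and $\TT$ are odd.
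\end{proof}

\subsection{KAM iteration}
For $\gamma>0$ let $\OO_\gamma$ be the set of $\omega\in\OO$ such that
\begin{equation}\label{dio}
|k\cdot\omega-\lambda_\alpha^\infty+\lambda_\beta^\infty|
\ge\gamma(1+|k|)^{-\tau_0}
\end{equation}
for all triples with $\chi=0$ and $k\ne0$. This condition involves only the NLS
equation. The parameters of the $m$-th step are:
\begin{itemize}
\item $\eps_m=\eps_0^{(3/2)^m}$, the size of the remainder;
\item $e_m=C_0c^{-2}\eps_m/\eps_0$, the size of $F(K^m)$;
\item $P_m=\eps_m^{-1/100}$ and $L_m=P_m^{1/\tau}$;
\item $\delta_m=2^{-m}\rho_0/12$ and $\rho_{m+1}=\rho_m-3\delta_m$, so that
$\rho_m\ge\rho_0/2$.
\end{itemize}
For large $c$ we have, for all $m$,
\[
e_m\le\eps_m,\qquad \delta_m^{-1}\le P_m,\qquad e^{-\delta_mL_m}\le\eps_m,
\]
and $P_m$ exceeds any given constant. Let $O_0=\OO_\gamma$. Given a normal form
$A^m$ on $O_m$, let
\[
O_{m+1}=\{\omega\in O_m:\ |\Delta|\ge P_m^{-1}\text{ for all non-trivial triples
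with }|k|\le L_m\},
\]
where the divisors are those of $A^m$.

\begin{lemma}[Iterative lemma]\label{IL}
If $c$ is large, then for every $m\ge0$ there are, on $O_m$, an even vector
$K^m$, an invertible even matrix $M^m$ and a normal form $A^m$ such that
\begin{equation}\label{ind}
\|F(K^m)\|_{\rho_m}\le e_m,\qquad \|R(K^m,M^m,A^m)\|^+_{\rho_m}\le\eps_m .
\end{equation}
Moreover, on $O_{m+1}$,
\begin{equation}\label{inc}
\begin{gathered}
\|K^{m+1}-K^m\|_{\rho_{m+1}}\le P_m^8e_m,\\
\|M^{m+1}-M^m\|_{\rho_{m+1}}+\|A^{m+1}-A^m\|^+_{0}\le\eps_m^{3/4}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
For $m=0$, \eqref{ind} is Proposition \ref{init}. Suppose that the first $m$
steps have been made. We drop the index $m$, write $+$ for $m+1$, and work on
$O_{m+1}$. By \eqref{inc} for the earlier steps, \eqref{Aclose} holds and $K$,
$M$, $M^{-1}$ are bounded by $C$. Put $E=F(K)$. Both $E$ and $R$ are odd.

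\textbf{Step 1. Correction of the torus.}
Let $\xi$ be given by Lemma \ref{hom} with $g=M^{-1}E$. Put $\zeta=M\xi$ and
$K_+=K+\zeta$. Then $\|\xi\|_\rho\le P^7e$ and $\|\zeta\|_\rho\le P^8e$. By
\eqref{conj},
\[
E_+:=F(K_+)=M(1-\Pi_L)M^{-1}E+MR\xi+\big(\N(K_+)-\N(K)-V(K)\zeta\big).
\]
Hence
\begin{equation}\label{Eplus}
\|E_+\|_{\rho-\delta}\le C(\eps e+P^7\eps e+P^{16}e^2)\le P^{17}\eps e\le e_+ .
\end{equation}

\textbf{Step 2. Correction of the frame.}
The remainder of $(K_+,M,A)$ is the odd matrix
$\tilde R=R+M^{-1}(V(K_+)-V(K))M$. By Lemma \ref{alg},
\[
\|\tilde R\|^+_{\rho-2\delta}\le\eps+C\delta^{-2}P^8e\le P^{11}\eps .
\]
Let $Y$ be given by Lemma \ref{hom} for $\tilde R$. Then
$\|Y\|^+_{\rho-2\delta}\le P^{21}\eps$, and $M_+=M(1+Y)$ is even and invertible.
We have
\begin{align*}
-\nu\cdot\D M_++(\BL+V(K_+))M_+&=M\big((A+\tilde R)(1+Y)-\nu\cdot\D Y\big)\\
&=M_+\big(A+[\tilde R]+Q\big),
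\end{align*}
where
\[
Q=(1+Y)^{-1}\big((1-\Pi_L)\tilde R+\tilde RY-Y[\tilde R]\big).
\]
Lemma \ref{alg} gives
$\|Q\|^+_{\rho_+}\le C(P^{11}+\delta^{-1}P^{32})\eps^2\le P^{34}\eps^2$. Write
$[\tilde R]=A'+\TT'$ as in \eqref{split}, and put $A_+=A+A'$. The new remainder
is $R_+=\TT'+Q$. The bounds \eqref{inc} follow from $P^{23}\eps\le\eps^{3/4}$.

\textbf{Step 3. The block $\TT'$ is quadratically small.}
We use the invariance of $F$ under translations of $\theta$. It gives
$dF(K_+)[\D_nK_+]=\D_nE_+$. Put $\xi^n=M_+^{-1}\D_nK_+$. By \eqref{conj},
\[
-\nu\cdot\D\xi^n+(A_++\TT'+Q)\xi^n=M_+^{-1}\D_nE_+ .
\]
Take the component $\sy_l$ at $k=0$. The first term vanishes at $k=0$, and the
row $\sy_l$ of $A_+$ is zero. Therefore
\[
\sum_{n'\in S}T'_{ln'}\,\xi^n_{\sx_{n'}}(0)
=\big(M_+^{-1}\D_nE_+-Q\xi^n\big)_{\sy_l}(0).
\]
By Lemma \ref{floq}(2), $W^{-1}\D_n\Phi$ is the unit vector of index $\sx_n$.
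Also $M_+-W$ and $K_+-\Phi$ are $O(\eps_0^{1/2})$. Hence the $b\times b$ matrix
$(\xi^n_{\sx_{n'}}(0))$ is $\Id+O(\eps_0^{1/2})$ in the Lipschitz norm, and it
has a bounded inverse. With \eqref{Eplus} we obtain
$\|\TT'\|^+_0\le P^{35}\eps^2$. Thus
$\|R_+\|^+_{\rho_+}\le P^{36}\eps^2\le\eps_+$.
\end{proof}

\subsection{KAM theorem}
Let $\mathcal C$ be the set of $c\ge1$ for which there are integers
$j,j'\ge0$ and $\varsigma$ with
\begin{equation}\label{Cset}
3\le\varsigma\le c^\kappa,\qquad |j-j'|\le c^{2\kappa},\qquad
|\Lambda_j+\Lambda_{j'}-\varsigma c^2|\le c^{2\kappa}.
\end{equation}
The following facts are proved in Section \ref{sec:meas}.

\begin{proposition}\label{meas}
The set $\bigcup_{\gamma>0}\OO_\gamma$ has full measure in $\OO$, and
$\int_{\mathcal C}c^{-\eta}\,dc<\infty$. For each $\gamma$ and all large $c$,
the set $\OO_{\gamma,c}=\bigcap_mO_m$ satisfies
\begin{equation}\label{measest}
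\meas(\OO_\gamma\setminus\OO_{\gamma,c})
\le C\big(c^{-2}+c^{-\eta}1_{\mathcal C}(c)\big).
\end{equation}
\end{proposition}

Each step of the construction is given pointwise in $(\omega,c)$ by explicit
formulas. Hence $\{(\omega,c):\omega\in\OO_{\gamma,c}\}$ is a Borel set.

\begin{theorem}[KAM theorem]\label{KAM}
For each $\gamma>0$ there is $c_*$ such that, for $c\ge c_*$ and
$\omega\in\OO_{\gamma,c}$, there is an even vector $K$ with
\[
F(K)=0,\qquad \|K-\Phi\|_{\rho_0/2}\le Cc^{-2}.
\]
The corresponding invariant torus of \eqref{KG2} is linearly stable.
\end{theorem}

\begin{proof}
By \eqref{inc}, $(K^m,M^m,A^m)$ converges to a limit $(K,M,A)$. By \eqref{ind},
$F(K)=0$ and $R(K,M,A)=0$. The corrections of $K$ with $m\ge1$ have total size
at most $\sum_{m\ge1}P_m^8e_m\le Cc^{-2}$. For $m=0$ we have $L_0\le c^\kappa$.
Lemma \ref{auto} below shows that the divisors in the formula for $\xi$ are then
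at least $\frac\gamma2(1+|k|)^{-\tau_0}$. Hence
$\|K^1-K^0\|_{\rho_0/2}\le Ce_0\le Cc^{-2}$. This proves the estimate, and it
shows that $K$ is an embedding for large $c$.

The linearized equation is $\dot\zeta=\ii(\BL+V(K)(\theta+\nu t))\zeta$. By
\eqref{R}, the substitution $\zeta=M(\theta+\nu t)\xi$ turns it into
$\dot\xi=\ii A\xi$, and $A$ has real spectrum. By \eqref{mom}, the entries of
$M(\theta)^{\pm1}$ decay exponentially in $|m_\alpha-m_\beta|$. So these
operators are bounded on every $H^s$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Let $\mathfrak m$ be the sum of the Lebesgue measure on $[1,\infty)$ and of the
Dirac masses at the $c_i$. A Borel set is negligible exactly when its
$\mathfrak m$-measure is finite.

\subsection{Proof of Theorem \ref{th1}}
By Lemma \ref{lem:reg} and Proposition \ref{meas}, almost every $I$ corresponds
to a point in one of countably many sets $\OO_\gamma$. Fix such a set. The right
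side of \eqref{measest} is $\mathfrak m$-integrable. By Fubini's theorem, the
set
\[
\mathcal E=[1,c_*)\cup\{c\ge c_*:\ \omega\notin\OO_{\gamma,c}\}
\]
is negligible for almost every $\omega\in\OO_\gamma$. For $c\notin\mathcal E$
take the torus of Theorem \ref{KAM}, translated in $\theta$ as in Lemma
\ref{floq}(1). By \eqref{mom},
$\sup_\theta\|K_c(\theta)-\Phi_I(\theta)\|_{H^s}\le C_sc^{-2}$. Gauge
equivariance gives
$e^{-\ii c^2t}\Phi_I(\theta+\nu t)=\Phi_I(\theta+\omega t)$, and \eqref{rate}
follows. \qed

\subsection{Proof of Theorem \ref{th2}}
Let $S_N=\{|n|\le N\}$ and $\omega^N=(\omega_n)_{n\in S_N}$. We write
$z=z_{\le N}+z_{>N}$. For $\mathbf r\in\R^{S_N}$, let $\mathbf r z_{\le N}$ be
the coordinatewise product. Put
\[
\mathcal J_N(z)=\det\partial_{\mathbf r}\,
\omega^N(\mathbf rz_{\le N}+z_{>N})\big|_{\mathbf r=\one}.
\]
This function is real analytic on $H^s$, by (B3) and Lemma \ref{L2}. If
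$\mathcal J_N(z)\ne0$, then $z_n\ne0$ for all $n\in S_N$. By \eqref{exp},
$\mathcal J_N$ is not identically zero. We call the actions of a finite-gap torus
\emph{good} if they satisfy the conclusion of Theorem \ref{th1}.

\textbf{Step 1. A null set of low frequencies.}
Let $N'>N$. On the open subset of $(0,\infty)^{S_{N'}}$ where
$\mathcal J_N\ne0$, the map
\[
I\mapsto\big(\omega^N(I),\,(I_n)_{N<|n|\le N'}\big)
\]
is a local diffeomorphism. By Theorem \ref{th1}, it sends the actions which are
not good into a null set $B_{N,N'}$. By Fubini's theorem there is a Borel null
set $Z_N\subset\R^{S_N}$ such that, for every $\varpi\notin Z_N$ and every
$N'>N$, the fibre of $B_{N,N'}$ over $\varpi$ is null.

\textbf{Step 2. Typical data.}
We claim that for $\mathbb P$-almost every $\varphi_0$, the point
$z=\B(\varphi_0)$ satisfies
\begin{equation}\label{typ}
\mathcal J_N(z)\ne0\quad\text{and}\quad\omega^N(z)\notin Z_N
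\qquad\text{for all }N .
\end{equation}
We may assume that $\mathbb P$ is the law of $\sum X_ne^{\ii nx}$. Conditionally
on the modes $|n|>\ell$, the modes $|n|\le\ell$ have a density on
$\C^{2\ell+1}$.

The function $g=\mathcal J_N\circ\B$ has no zero in some ball of radius $r$
centered at a trigonometric polynomial, of degree $\ell_0$ say. Let
$\ell\ge\ell_0$, and fix a tail $\varphi_{>\ell}$ of norm less than $r$. Then
$g(\,\cdot\,+\varphi_{>\ell})$ is a non-zero analytic function on
$\C^{2\ell+1}$, so its zero set is null. Thus
$\mathbb P(g=0,\ \|\varphi_{>\ell}\|_{H^s}<r)=0$. Letting $\ell\to\infty$ gives
$\mathbb P(g=0)=0$.

Where $g\ne0$, the differential of $\omega^N\circ\B$ is onto. Its restriction to
the modes $|n|\le\ell$ is then onto for some $\ell$. For fixed $\ell$ and fixed
tail, the points of $\C^{2\ell+1}$ at which this restriction is onto and
$\omega^N\circ\B\in Z_N$ form a null set, since the preimage of a null set under
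a submersion is null. This proves the claim.

\textbf{Step 3. Uniform approximation by good finite-gap solutions.}
Let $z$ satisfy \eqref{typ}, and let $\delta>0$. The torus
$\B(\mathcal T(\varphi_0))$ is compact in $H^s$. So there is $r>0$ such that
\begin{equation}\label{unif}
\|\B^{-1}(y')-\B^{-1}(y)\|_{H^s}\le\delta\quad\text{if }
y\in\B(\mathcal T(\varphi_0))\text{ and }\|y'-y\|_{H^s}\le r .
\end{equation}
Choose $N$ with $\|z_{>N}\|_{H^s}\le r/4$. Let $y$ be supported on $|n|>N$ and
close to $z_{>N}$. The implicit function theorem gives $\mathbf r(y)$ close to
$\one$ such that $z'=\mathbf r(y)z_{\le N}+y$ satisfies
\[
\omega^N(z')=\omega^N(z),\qquad \mathcal J_N(z')\ne0,\qquad
\|z'-z\|_{H^s}\le r/4 .
\]
For large $N'$ we can take $y$ supported on $N<|n|\le N'$, with all these
coordinates non-zero, and with $(|y_n|^2)$ outside the fibre of $B_{N,N'}$ over
$\omega^N(z)$. Then the actions of $z'$ are good. The low modes of $z$ and $z'$
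rotate with the same frequencies. Hence, for all $t$,
\[
\|z'(t)-z(t)\|_{H^s}\le\|(z'-z)_{\le N}\|_{H^s}+\|z'_{>N}\|_{H^s}
+\|z_{>N}\|_{H^s}\le r .
\]
By \eqref{unif}, the good finite-gap solution $\B^{-1}(z'(t))$ stays within
$\delta$ of $\varphi(t)$ for all $t\in\R$.

\textbf{Step 4. Proof of (1).}
Apply Step 3 with $\delta=1/l$, $l=1,2,\dots$. Theorem \ref{th1} gives
negligible sets $\mathcal E_l$ and, for $c\notin\mathcal E_l$, solutions
$\psi_{c,l}$ with
\[
\sup_t\|e^{-\ii c^2t}\psi_{c,l}(t)-\varphi(t)\|_{H^s}\le l^{-1}+C^{(l)}c^{-2}.
\]
Choose $x_l\uparrow\infty$ with $C^{(l)}x_l^{-2}\le1/l$ and
$\mathfrak m(\mathcal E_l\cap[x_l,\infty))\le2^{-l}$. The set
$\mathcal E=[1,x_1)\cup\bigcup_l(\mathcal E_l\cap[x_l,x_{l+1}))$ is negligible.
For $c\in[x_l,x_{l+1})\setminus\mathcal E$ put $\psi_c=\psi_{c,l}$. The error is
then at most $2/l$.

\textbf{Step 5. Proof of (2).}
Let $\varphi_0$ be arbitrary and $\delta>0$. The bound \eqref{unif} still holds
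for some $r$. By Lemma \ref{lem:reg} we can choose a set $S=S_N$ and a ball
$\OO$ all of whose finite-gap tori are within Hausdorff distance $\delta$ of
$\mathcal T(\varphi_0)$. Choose $\gamma$ with $\meas\OO_\gamma>0$. By
\eqref{measest}, $\OO_{\gamma,c}$ is non-empty for every large $c$. Theorem
\ref{KAM} then gives an NLKG torus within $2\delta$ of $\mathcal T(\varphi_0)$
for every large $c$. Now let $\delta$ tend to zero slowly as $c\to\infty$. \qed

\subsection{Proof of Theorem \ref{th3}}
Put $\mathcal G(u)=\int_\T u^3u_x^3\,dx$.

\begin{lemma}\label{virial}
Let $\psi\in C(\R;H^2)$ solve \eqref{KG2} and be bounded in $H^2$ for $t\ge0$.
Then $\lim_{T\to\infty}T^{-1}\int_0^T\mathcal G(u(t))\,dt=0$.
\end{lemma}

\begin{proof}
First let $u$ be smooth. Put $\partial_\pm=c^{-2}\partial_t\pm c^{-1}\partial_x$
and $u_\pm=\partial_\pm u=v\pm u_x/c$. Equation \eqref{KG} reads
$\partial_+\partial_-u=-h(u)$, with $h(u)=u+c^{-2}u^3$. Therefore
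\[
\partial_\mp(\partial_\pm u_\pm)^2
=-\partial_\pm\big(h'(u)u_\pm^2\big)+h''(u)u_\pm^3,\qquad
\partial_\mp u_\pm^4=-4h(u)u_\pm^3 .
\]
Since $h''-6c^{-2}h=-6c^{-4}u^3$, the quantities
\[
Q_\pm=\int\Big((\partial_\pm u_\pm)^2+\frac3{2c^2}u_\pm^4+h'(u)u_\pm^2\Big)dx
\]
satisfy $\dot Q_\pm=-6c^{-2}\int u^3u_\pm^3\,dx$. Subtracting the two identities,
\[
\frac d{dt}(Q_+-Q_-)=-12c^{-5}\Big(3c^2\int u^3v^2u_x\,dx+\mathcal G(u)\Big).
\]
From $u_t=c^2v$ and $v_t=u_{xx}-c^2u-u^3$ we also get, after integration by
parts,
\[
\frac d{dt}\int u^4vu_x\,dx=2c^2\int u^3v^2u_x\,dx-2\mathcal G(u).
\]
Together these give the exact identity
\begin{equation}\label{ident}
4\,\mathcal G(u)=-\frac d{dt}\Big(\frac{c^5}{12}(Q_+-Q_-)
+\frac32\int u^4vu_x\,dx\Big).
\end{equation}
By the equation,
$\partial_\pm u_\pm=2c^{-2}u_{xx}\pm2c^{-1}v_x-h(u)$. So, for fixed $c$, the
bracket in \eqref{ident} is a continuous function of $\psi\in H^2$, bounded on
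bounded sets. The flow is continuous on $H^2$, so the integrated form of
\eqref{ident} extends to $H^2$ solutions. The lemma follows.
\end{proof}

For a finite-gap torus put
$g(\theta)=\mathcal G(\sqrt2\operatorname{Re}\Phi_I(\theta))$, with Fourier
coefficients $\hat g(k)$, and
\[
g_{\rm res}(\theta)=\sum_{\sigma(k)=0,\ k\cdot\omega(I)=0}
\hat g(k)e^{\ii k\cdot\theta}.
\]

\textbf{Step 1. The obstruction.}
Let $\varphi(t)=\Phi_I(\theta+\omega t)$, and suppose that
$\|e^{-\ii c^2t}\psi(t)-\varphi(t)\|_{H^2}\le\delta\le1$ for $t\ge0$. The
operator $D_c^{-1/2}$ is a contraction, and $\varphi$ is smooth. By
\eqref{taylor},
\[
\|u(t)-\sqrt2\operatorname{Re}\Phi_I(\theta+\nu t)\|_{H^2}\le C(\delta+c^{-2}).
\]
Since $\mathcal G$ is Lipschitz on bounded sets of $H^2$, Lemma \ref{virial}
shows that the time average of $g(\theta+\nu t)$ is $O(\delta+c^{-2})$. This
average equals $\sum_{k\cdot\nu=0}\hat g(k)e^{\ii k\cdot\theta}$. The terms with
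$\sigma(k)\ne0$ have $|k|\ge c^2/C$, and so contribute $O(c^{-2})$. Therefore
$|g_{\rm res}(\theta)|\le C(\delta+c^{-2})$. It thus suffices to find tori on
which $g_{\rm res}\not\equiv0$.

\textbf{Step 2. Examples.}
Take $S=\{0,1,3,4\}$ and $k^*=(1,-2,2,-1)$. Then
\[
\sum k_n^*=\sum k^*_nn=\sum k^*_nn^2=0,\qquad \sum k_n^*n^3=-12 .
\]
For $I=\eps(1+y,1,1,1)$ with $|y|\le\frac12$, \eqref{exp} gives
$k^*\cdot\omega(I)=-\frac34\eps y+O(\eps^2)$. For small $\eps$ this vanishes at
some $y=O(\eps)$. Next, integration by parts gives
\[
\mathcal G(u)=\frac1{10}\int u^5u_{xxx}\,dx
=-\frac{\ii\pi}{30}\sum_{j_1+\dots+j_6=0}(j_1^3+\dots+j_6^3)\,
u_{j_1}\cdots u_{j_6}.
\]
By (B1), $\Phi_I(\theta)=\sum_n\sqrt{I_n}e^{\ii\theta_n}e^{\ii nx}+O(\eps)$. At
leading order, the only terms which contribute to $\hat g(k^*)$ are those in
which $(j_1,\dots,j_6)$ is a permutation of $(0,3,3,-1,-1,-4)$. For them
$\sum j_i^3=-12$. Hence $\hat g(k^*)=a\eps^3+O(\eps^{7/2})$ with $a\ne0$. So
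$g_{\rm res}\not\equiv0$ for small $\eps$, and any $\theta$ with
$g_{\rm res}(\theta)\ne0$ gives an example.

These examples are arbitrarily small. For an integer $l\ge1$, the function
$l\varphi(l^2t,lx)$ is again a solution of \eqref{NLS}. Step 1 applies to it,
with $g_{\rm res}$ multiplied by $l^9$. This gives arbitrarily large examples.
\qed

\section{Measure estimate}\label{sec:meas}

This section proves Proposition \ref{meas}. We use repeatedly the following
consequence of Fubini's theorem. Suppose that a function on a Borel set
$O\subset\OO$ has all its difference quotients in one fixed direction at least
$1/C$. Then the set where its absolute value is less than $t$ has measure at
most $C't$. We call such a function \emph{transversal}.

The Lipschitz constants of the $\omega_j$, and by \eqref{Aclose} those of the
$\Omega_j$, are uniformly bounded. So there is $k_*$, independent of $c$ and
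$m$, such that for $|k|\ge k_*$ all divisors are transversal in the direction
of $k$. This includes the expression inside the absolute value in \eqref{dio}.

\begin{lemma}\label{measNLS}
The set $\bigcup_{\gamma>0}\OO_\gamma$ has full measure in $\OO$.
\end{lemma}

\begin{proof}
Let $\Delta^\infty=k\cdot\omega-\lambda^\infty_\alpha+\lambda^\infty_\beta$, with
$\chi=0$ and $k\ne0$. In \eqref{exp} the terms in $\mu$ cancel, so
$\Delta^\infty=\mathrm{const}-\frac34k\cdot I+O(|I|^2)$. Thus $\Delta^\infty$ is
a non-constant analytic function of $I\in(0,\infty)^S$, and its zero set is
null.

If $\alpha=\beta$, then $\Delta^\infty=k\cdot\omega$. Suppose that
$\alpha\ne\beta$ and that $|\Delta^\infty|\le1$ at some point of $\OO$. We claim
that $|m_\alpha|+|m_\beta|\le C|k|$. This follows from the momentum rule if one
index is tangential, or if $q_\alpha=q_\beta$ and $j_\alpha=-j_\beta$. In all
other cases it follows from
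$|\lambda_\alpha^\infty-\lambda_\beta^\infty|
\ge\frac12(|j_\alpha|+|j_\beta|)-C$.

So for each $k$ at most $C|k|$ different functions matter. By transversality and
the convergence of $\sum_k|k|(1+|k|)^{-\tau_0}$, the Borel--Cantelli lemma
applies. Almost every $\omega$ violates \eqref{dio} with $\gamma=1$ for only
finitely many of these functions, and is a zero of none of them.
\end{proof}

From now on the divisors are those of $A^m$, on $O_m\subset\OO_\gamma$. We call
a triple a \emph{pair triple} if one of its indices is high,
$q_\alpha=-q_\beta$, and $q_\beta\sigma(k)\le-3$. These are the resonances
described in item (ii) of the introduction.

\begin{lemma}\label{auto}
Let $c$ be large. If a non-trivial triple with $|k|\le c^\kappa$ is not a pair
triple, then $|\Delta|\ge\frac\gamma2(1+|k|)^{-\tau_0}$ on $O_m$.
\end{lemma}

\begin{proof}
Suppose that both indices are low. By \eqref{Om0} and \eqref{Aclose},
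\[
\Delta=c^2\chi+\Delta^\infty+O(c^{-1/10}),\qquad \Delta^\infty=O(J^2).
\]
If $\chi\ne0$, then $|\Delta|\ge c^2/2$. If $\chi=0$, then $k\ne0$, and we use
\eqref{dio} and $\kappa\tau_0<1/10$.

Suppose that one index is high. Then both are normal, and
$\Delta=\Delta^{\rm f}+O(1)$. By Lemma \ref{high} it remains to consider case
(a). There $\Delta=k\cdot\omega$, $\chi=0$ and $k\ne0$, so \eqref{dio} applies.
\end{proof}

\begin{lemma}\label{pair}
Let $c$ be large. Consider the pair triples with $|k|\le c^\kappa$ for which
$|\Delta|\le1$ at some point of $O_m$. There are none if $c\notin\mathcal C$.
For each $k$ there are at most four. Each of their divisors is transversal.
\end{lemma}

\begin{proof}
Put $\varsigma=|\sigma(k)|\ge3$. We have $j_\alpha=-j_\beta-q_\beta k\cdot\nn$
and $\Delta=k\cdot\nu+q_\beta(\Omega_{j_\alpha}+\Omega_{j_\beta})$. Hence
\begin{equation}\label{pairres}
|\Lambda_\alpha+\Lambda_\beta-\varsigma c^2|\le C|k|\le Cc^\kappa ,
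\end{equation}
which implies $c\in\mathcal C$. Fix $k$, $q_\beta$ and the sign of $j_\beta$.
When $|j_\beta|$ increases by one, $\Lambda_\alpha+\Lambda_\beta$ increases by at
least $J/2$, by \eqref{gap}. So at most one $j_\beta$ satisfies
\eqref{pairres}.

Transversality is already known for $|k|\ge k_*$. Let $|k|<k_*$. By
\eqref{pairres}, both $\langle j_\alpha/c\rangle$ and $\langle j_\beta/c\rangle$
equal $\varsigma/2+O(c^{-1})$. Thus both indices are high, and
$w_\alpha^2+w_\beta^2=4/\varsigma+O(c^{-1})$. Since
$q_\beta\varsigma=-\sigma(k)$, \eqref{Om0} and \eqref{Aclose} give
\[
\Delta=\mathrm{const}+k\cdot\omega-\frac{4}{\sigma(k)}\,\mu(\omega)
+O(c^{-1/10})
\]
in the Lipschitz norm. The gradient of the main part is
$-\frac4{\sigma(k)}\big(\nabla\mu-\frac14\sigma(k)k\big)$. By \eqref{ball}, its
component along $g_*-\frac14\sigma(k)k$ has constant sign on $\OO$, and absolute
value at least $4r_*/k_*$.
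\end{proof}

\begin{lemma}\label{thin}
We have $\meas(\mathcal C\cap[x,2x])\le Cx^{6\kappa}$ for large $x$. Hence
$\int_{\mathcal C}c^{-\eta}dc<\infty$.
\end{lemma}

\begin{proof}
If \eqref{Cset} holds for some $c\in[x,2x]$, then
$2\langle j/c\rangle=\varsigma+o(1)$, so $x\le j\le Cx^{1+\kappa}$. This leaves
at most $Cx^{1+4\kappa}$ choices of $(\varsigma,j,j')$. For each of them, the
function $c\mapsto\langle j/c\rangle+\langle j'/c\rangle$ has derivative at most
$-1/(10x)$ on $[x,2x]$. It must be within $Cx^{2\kappa-2}$ of $\varsigma$, which
confines $c$ to an interval of length $Cx^{2\kappa-1}$. The second claim follows
from $6\kappa<\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{meas}]
It remains to prove \eqref{measest}. We estimate $O_m\setminus O_{m+1}$, and
write $L=L_m$, so that $P_m=L^\tau$. For large $c$ we have
$\frac\gamma2(1+L)^{-\tau_0}\ge L^{-\tau}$. So the triples with $|k|\le L$
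covered by Lemma \ref{auto} remove nothing. By Lemma \ref{pair} and the choice
of $k_*$, each of the other non-trivial triples removes a set of measure at most
$CL^{-\tau}$.

\textbf{Case 1.} $L\le c^\kappa$.
By Lemma \ref{pair}, the measure removed is at most
$CL^{b-\tau}1_{\mathcal C}(c)$. We have $L_{m+1}\ge2L_m$ and $\tau\ge2b$. So the
sum over all such steps is at most
\[
CL_0^{-\tau/2}1_{\mathcal C}(c)=Cc^{-\eta}1_{\mathcal C}(c).
\]

\textbf{Case 2.} $L>c^\kappa$.
There are at most $CL^{b+\tau_1}$ triples with $|k|\le L$ and
$|m_\beta|\le L^{\tau_1}$. By \eqref{expo}, they remove a set of measure at most
$CL^{b+\tau_1-\tau}=CL^{-3/\kappa}$.

Now let $|m_\beta|>L^{\tau_1}$, and note that $L^{\tau_1}\ge c^3L^{p+1}$. Both
indices are normal. If $q_\alpha=-q_\beta$, then
$|\Delta|\ge cL^{\tau_1}-Cc^2L\ge1$. If $q_\alpha=q_\beta$, then $k\ne0$, and
$j_\alpha$ and $j_\beta$ have the same sign. By \eqref{Aclose},
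$\Omega_j=c|j|+O(c^3/|j|)$. Hence
\[
\Delta=k\cdot\nu-\operatorname{sgn}(j_\beta)\,c\,k\cdot\nn+O(L^{-p-1}).
\]
So $|\Delta|\ge L^{-p}\ge L^{-\tau}$ for all these triples, provided that
\[
|k\cdot\nu\pm c\,k\cdot\nn|\ge2L^{-p}\qquad\text{for }0<|k|\le L .
\]
These last conditions fail on a set of measure at most
$CL^{b-p}=CL^{-3/\kappa}$. The sum over all steps with $L_m>c^\kappa$ is at most
$Cc^{-3}$.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{L2}}
The contraction argument of \cite{Bou93} applies equally to the complexified
system for $(\varphi,\bar\varphi)$. Near any point of $H^0$, the solution
therefore depends holomorphically on the initial datum, as an element of
$C([-t_0,t_0];H^0\times H^0)$, for some $t_0>0$. Hence $g=z_n(\cdot)$ is a
holomorphic function of the initial values $(z,\bar z)$ near any given $z^0$,
with values in $C([-t_0,t_0])$.

On $H^1$ we have $g=e^{\ii\omega_nt}z_n$. By density, $g$ is multiplied by
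$e^{\ii y}$ when $(z_n,\bar z_n)$ is replaced by
$(e^{\ii y}z_n,e^{-\ii y}\bar z_n)$. So if $z_n^0=0$, every term of the Taylor
series of $g$ in $(z_n,\bar z_n)$ is divisible by $z_n$. In all cases $h=g/z_n$
is holomorphic near $z^0$, and $h=1$ at $t=0$. For small $t_1>0$ and $z$ near
$z^0$ we have $|h-1|<\frac12$ on $[0,t_1]$. Then $(\ii t_1)^{-1}\log h(t_1)$ is
analytic and agrees with $\omega_n$ on $H^1$. These local extensions are
compatible by density, and the formula for the flow extends by continuity. \qed

\subsection{Proof of Lemma \ref{floq}}

\textbf{Step 1. A reversible choice of phases.}
Let $\varrho\varphi(x)=\overline{\varphi(-x)}$. This map conjugates each Fourier
coefficient, so it is an anti-symplectic involution. If $(f_1,f_2)(x)$ is an
eigenfunction of the Zakharov--Shabat operator with potential $\varphi$, then
$(f_2,f_1)(-x)$ is one for $\varrho\varphi$, with the same eigenvalue. By (B2),
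the anti-symplectic involution $\tilde\varrho=\B\varrho\B^{-1}$ preserves every
action. It therefore reverses the flow of every action:
\begin{equation}\label{rev}
\tilde\varrho(e^{\ii y}z)=e^{-\ii y}\tilde\varrho(z)
\qquad\text{for finitely supported }y\in\R^\Z .
\end{equation}
Write $\tilde\varrho(\sqrt I)=e^{2\ii\theta_0}\sqrt I$, with $\theta_0$ analytic
on $\OO$. By \eqref{rev}, $z^*=e^{\ii\theta_0}\sqrt I$ is a fixed point of
$\tilde\varrho$.

For $j\notin S$, the rotations of the $j$-th coordinate fix $z^*$, and
$d\tilde\varrho(z^*)$ reverses them. So $d\tilde\varrho(z^*)$ maps the $j$-th
coordinate plane to itself, by $\zeta\mapsto a_j^2\bar\zeta$ with $|a_j|=1$. By
(B4), $\tilde\varrho-\varrho$ is analytic from $H^1$ to $H^2$. Hence
$a_j^2=1+O(\langle j\rangle^{-1})$ in $C^1(\OO)$, and we can choose the square
roots so that
\begin{equation}\label{aj}
|a_j-1|_\OO\le C\langle j\rangle^{-1}.
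\end{equation}
In the coordinate $\zeta/a_j$ of that plane, $d\tilde\varrho(z^*)$ is complex
conjugation.

\textbf{Step 2. Definition of $\Phi$ and $W$.}
We work in the doubled coordinates $(z,\bar z)$, indexed by $\X$, and complexify
all differentials. Put
\[
z(\theta)=e^{\ii\theta}z^*,\qquad \Phi(\theta)=\B^{-1}(z(\theta)),\qquad
W(\theta)=d\B^{-1}(z(\theta))\,Z(\theta).
\]
The columns $\sy_n$ and $\sx_n$ of $Z$ are $\partial_{\omega_n}z$ and $\D_nz$.
The columns $(j,1)$ and $(j,-1)$ are the corresponding unit vectors multiplied
by $a_j$ and $\bar a_j$. The matrix $Z$ is invertible, because $I_n>0$ for
$n\in S$ and $\omega\mapsto I$ is a diffeomorphism. So $W$ is invertible.

Gauge transformations and translations act on the torus by
$\theta\mapsto\theta+y\one$ and $\theta\mapsto\theta+y\nn$. They commute with
$\B$, so $\Phi$ and $W$ are neutral and obey \eqref{mom}. From
$\varrho\B^{-1}=\B^{-1}\tilde\varrho$ and Step 1 we get
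$\overline{\Phi(\theta)}=\Phi(-\theta)$ and $\overline{W(\theta)}=W(-\theta)$.
Thus their Fourier coefficients are real. Since $\B$ is a real map,
$\Phi_{\bar\alpha}=\overline{\Phi_\alpha}$ and
$W_{\bar\alpha\bar\beta}=\iota_\beta\overline{W_{\alpha\beta}}$. So $\Phi$ and
$W$ are even.

By (B3), $\Phi$ solves \eqref{NLSlat}. Differentiating this equation in
$\theta_n$ and in $\omega_n$ gives the columns $\sx_n$ and $\sy_n$ of
\eqref{Weq}. Let $\beta$ be normal. Linearizing the flow in (B3) shows that
$e^{\ii\lambda_\beta^\infty t}W_{\cdot\beta}(\theta+\omega t)$ solves the
linearized NLS equation. This is the column $\beta$ of \eqref{Weq}.

\textbf{Step 3. Bounds.}
By (B1) and compactness, $\Phi$ and $(d\B^{-1}(z(\theta)))^{\pm1}$ extend
holomorphically and boundedly to a complex neighbourhood of $\T^S\times\OO$. They
take values in $H^1\times H^1$ and in the bounded operators on that space. By
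(B4), the same holds for $d\B^{-1}(z(\theta))-\Id$, as an operator into
$H^2\times H^2$. We apply Cauchy's estimates and \eqref{aj}. For some $\rho>0$,
the entries of $\Phi$ and $W^{\pm1}$ are bounded in $|\cdot|_\OO$ by
\[
Ce^{-\rho|k|}\langle m_\beta\rangle\langle m_\alpha\rangle^{-1},
\]
and the left side of \eqref{smooth} is bounded by
\[
Ce^{-\rho|k|}\big(\langle m_\beta\rangle\langle m_\alpha\rangle^{-2}
+\langle m_\beta\rangle^{-1}\big).
\]
By \eqref{mom}, $\langle m_\beta\rangle\le C(1+|k|)\langle m_\alpha\rangle$ on
the non-zero entries. Statement (3) follows with
$\rho_0=\min(\rho/6,1/4)$. \qed

\end{document}
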